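\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{prop}{Proposition}
\newtheorem{nt}{Remark}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\proof}{\noindent{\bf Proof.\ }}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\gr}{\operatorname{gr}}
\begin{document}
\title{Krichever correspondence for commuting\\ partial differential operators}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine which Schur pairs of the higher-dimensional Krichever correspondence come from commuting partial differential operators. The answer holds for elliptic rings of scalar operators of every rank, in any number of variables. A pair comes from such a ring if and only if it passes a test in finitely many two-dimensional local fields. In each of them it must define a point of the ordinary Sato Grassmannian whose Baker--Akhiezer function is quasi-classical.

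For constant principal symbols we deduce the form of the operators. After a gauge transformation, all coefficients are polynomials in $x$ and in finitely many functions $f(\alpha\cdot x)$ of one variable. In particular, their poles lie on hyperplanes. Conversely, every finite arrangement of hyperplanes is the polar set of an elliptic ring of rank one.
\end{abstract}

\section{Introduction}

Commutative rings of ordinary differential operators were classified by Krichever \cite{K1}, \cite{K2}. In the algebraic form of his theory \cite{M}, such a ring is encoded by a Schur pair of subspaces in $\C((z))$, and the pair is encoded by a curve with a sheaf. Parshin \cite{P} for surfaces, and Osipov \cite{O} in all dimensions, attached analogous pairs in an $n$-dimensional local field to a projective variety with a flag and a bundle. This gives the geometric half of the correspondence.

The other half should lead back to differential operators. Zheglov \cite{Z1}, \cite{Z2} showed that suitable Schur pairs classify commutative subrings of a completed ring, whose elements may have infinite order in $\partial$. Kurke, Osipov and Zheglov \cite{KOZ}, \cite{KZ} attached geometric data to rings of genuine partial differential operators and found necessary conditions on these data. They left open the question which data occur. The known examples are few, and the main ones are of Calogero--Moser type \cite{CV}, \cite{CFV}.

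We consider the rings of \cite[Theorem 2.1]{KOZ}, which we call {\em elliptic}. They contain $n$ operators whose principal symbols $P_1,\dots,P_n$ at the origin have no common nontrivial zero. We obtain three results.

{\em The correspondence} (Theorem \ref{t1}). Every irreducible factor of the Jacobian of $P_1,\dots,P_n$ defines a two-dimensional local field $\kappa((t))((\hbar))$. A Schur pair comes from differential operators if and only if, in each of these fields, it defines a point of the Sato Grassmannian over $\kappa((\hbar))$ whose Baker--Akhiezer function $\Psi$ satisfies $\log\Psi=O(\hbar^{-1})$. The pair then determines the ring up to a change of variables and a gauge transformation. The rank is arbitrary, and the principal symbols need not be constant.

{\em The coefficients} (Theorem \ref{t2}). Suppose that the principal symbols are constant, as in \cite{K1}, \cite{CV}. Then, in a suitable gauge, all coefficients of all operators of the ring are polynomials in $x$ and in functions $f(\alpha\cdot x)$ of one variable. The covectors $\alpha$ belong to an explicit finite set, which depends only on the symbols.

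{\em The singularities} (Theorem \ref{t3}). The poles of such a ring lie on hyperplanes. Every finite arrangement of affine hyperplanes occurs, and it occurs for an algebraically integrable system in the sense of \cite{BEG}. So integrability imposes no reflection symmetry and no locus equations on the arrangement, in contrast to the case of Schr\"odinger operators \cite{CFV}.

If $n=1$, no such test is needed in Sato's theory. If $n=2$, then $\kappa=\C$, and the test takes place in Parshin's field $\C((t))((\hbar))$ at finitely many points of $\mathbb P^1$. The test consists of infinitely many explicit polynomial equations. We do not list their solutions, and we do not identify the functions $f$, which can be arbitrary.

\medskip
The plan is the following. In \S2 we collect lemmas on the Sato Grassmannian over $\kappa((\hbar))$ and on commutative algebra. In \S3 we construct the Schur pair of a system of operators and localize it. In \S4 we prove the correspondence. In \S5 and \S6 we apply it to coefficients and singularities.

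For the {\em potential} of an integrable Schr\"odinger operator, decompositions into functions of one variable are known, see \cite{OS}, \cite{Osh}, and the hyperplane theorem is due to Berest and Veselov \cite{BV}. The potential satisfies a linear equation. The remaining coefficients satisfy equations with nonlinear right-hand sides, and the point of Theorem \ref{t2} is that solving them never produces iterated integrals.

Several of our tools are not new. The WKB construction is classical, and the quasi-classical condition for KP wave functions is that of Takasaki and Takebe \cite{TT}. The conditions of quasi-invariance come from \cite{CV}. The elementary factors in \S6 are Darboux transformations of the kind introduced by Berest and Kasman \cite{BK}, whose rings are not required to be elliptic.

\bigskip
The following notation is fixed throughout.

$V=\C^n$ with $n\ge2$. We write $x\in V$ and $k\in V^*$, and $k\cdot x$ is the pairing.

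$\cO=\C[[x]]$, $D=\cO[\partial_1,\dots,\partial_n]$, $S=\C[k]$. The principal symbol of $L\in D$ is $\sigma(L)(x,k)$. For $\alpha\in V^*$, the operator $\partial_\alpha$ differentiates functions of $k$ in the direction $\alpha$.

$P=(P_1,\dots,P_n)$ are homogeneous polynomials in $S$ of degrees $d_i>0$ whose only common zero is the origin. Thus $P:V^*\to\C^n$ is finite, and $J=\det(\partial P_i/\partial k_j)\ne0$.

$F$ is the ring of series $\sum_{j\le m}f_j$, where $f_j\in S[1/J]$ is homogeneous of degree $j$. The highest nonzero $f_j$ is the {\em leading term}, and its degree is $\deg f$. For a subspace $W\subset F$, the span of its leading terms is $\gr W$.

For a power series in $x$, $y$ or $z$, the symbol $\deg$ always means the supremum of the degrees of its Taylor coefficients.

\section{Technical lemmas}

Let $\kappa\supset\C$ be a field. Put
$$
\Lambda=\kappa((\hbar)),\qquad E=\kappa((t))((\hbar))=E^+\oplus E^-,
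$$
$$
E^+=\kappa[[t]]((\hbar)),\qquad E^-=t^{-1}\kappa[t^{-1}]((\hbar)).
$$
We write $f=f_++f_-$ for the regular and polar parts, and $\deg f=-\operatorname{ord}_\hbar f$. A sequence in $E$ {\em converges} if its degrees are bounded above and the coefficient of each $\hbar^j$ converges in $\kappa((t))$. Multiplication by a fixed element preserves convergence.

\medskip
\noindent{\bf Definition.} {\em A {\rm lattice} is the graph $\cL=\{f+\gamma f: f\in E^+\}$ of a $\Lambda$-linear map $\gamma:E^+\to E^-$ such that
\begin{enumerate}
\item $\gamma(1)=0$, and $\deg\gamma f<\deg f$ for $f\ne0$;
\item for every $N$ there is $M$ such that $\deg\gamma f\le-N$ for all $f\in t^M\kappa[[t]][[\hbar]]$.
\end{enumerate}}

By these conditions a lattice is closed under limits. The subspace
$$
U=\{f+\gamma f:f\in\Lambda[t]\}\subset\Lambda((t^{-1}))
$$
is a point of the big cell of the Sato Grassmannian over $\Lambda$, and it determines $\cL$. Its {\em Baker--Akhiezer function} is the series $\Psi\in U[[y]]$ with
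\begin{equation}\label{BA}
e^{-yt/\hbar}\Psi\in1+E^-[[y]].
\end{equation}
Since $E=\cL\oplus E^-$, condition (\ref{BA}) determines the Taylor coefficients of $\Psi$ one after another, even within $\cL[[y]]$. They form a basis of $U$. We have $\Psi(0)=1$ and $(\log\Psi)_+=yt/\hbar$.

Call $\varphi\in\cL[[y]]$ a {\em WKB curve} if
$$
\varphi(0)=1,\qquad \deg\log\varphi\le1,\qquad\deg(\varphi'(0)-t/\hbar)\le0 .
$$
Call it {\em flat} if, moreover, $\deg(\log\varphi-yt/\hbar)\le0$.

Fix a WKB curve $\varphi$. Let $\cN=\kappa((t))[[\hbar,y]][\hbar^{-1}]$ be the ring of series in $E[[y]]$ of finite degree. For $f\in\cN$ we have
$$
\hbar\partial_y(\varphi f)=\varphi\,(t+\Theta)f,\qquad \Theta=\hbar\partial_y+\hbar\varphi'/\varphi-t .
$$
The operator $\Theta$ commutes with $t$ and does not raise the degree. If $y$ has weight $1$ and $\hbar$ has weight $2$, then $\Theta$ raises the weight. So for $a\in E^+$ we can define an operator $\hat a$ on $\varphi\cN$ by the convergent series
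\begin{equation}\label{hat}
\hat a(\varphi f)=\varphi\sum_{i\ge0}\frac1{i!}\,\partial_t^ia\cdot\Theta^if .
\end{equation}

\begin{lemma}\label{l1}
The operator $\hat a$ preserves $\varphi\cN\cap\cL[[y]]$. The map $a\mapsto(\hat a\varphi)(0)$ is a bijection $E^+\to\cL$ which preserves leading terms.
\end{lemma}
\proof If $a\in\Lambda[t]$, then $\hat a=a(\hbar\partial_y)$, and the first claim is clear. For general $a$, truncate $a$ in $t$. By (\ref{hat}) the Taylor coefficients of the results converge, and $\cL$ is closed.

For $i\ge1$ the series $\Theta^i1$ has positive weight, so its value at $y=0$ is divisible by $\hbar$. Hence $(\hat a\varphi)(0)$ and $a$ have the same leading term. Surjectivity follows by successive approximation in $\hbar$. This proves Lemma \ref{l1}.

\medskip
Let $z$ be a finite set of variables, and let $1\le m\le\infty$, where $(z)^\infty=0$. Put
$$
Q_m=\{u\in\cL[[z]]/(z)^m:\ u(0)=1,\ \deg\log u\le1\}.
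$$

\begin{lemma}\label{l2}
The formula $u_a=(\exp(\hat a)\varphi)|_{y=0}$ gives a bijection
$$
\{a\in E^+[[z]]/(z)^m:\ a(0)=0,\ \deg a\le1\}\longrightarrow Q_m .
$$
In particular, the maps $Q_{m+1}\to Q_m$ are surjective. If $\varphi$ is flat, then $\deg(\log u_a-a)\le0$.
\end{lemma}
\proof By Lemma \ref{l1}, $u_a$ has coefficients in $\cL$. Write $\exp(s\hat a)\varphi=\varphi e^G$. Each coefficient of $G$ in $z$ is a polynomial in $s$ over $\cN$. We have $G|_{s=0}=0$ and
$$
\partial_sG=\sum_{i\ge0}\frac1{i!}\,\partial_t^ia\cdot(\Theta+\hbar\,\partial_yG)^i1 .
$$
Since $a\in(z)$, the right side modulo $(z)^{l+1}$ depends only on $G$ modulo $(z)^l$. If $\deg G\le1$, then $\Theta+\hbar\partial_yG$ does not raise the degree. Induction on $l$ therefore gives $\deg G\le1$. Hence $u_a\in Q_m$.

If $\varphi$ is flat and $\deg(G-sa)\le0$, then $\Theta+\hbar\partial_yG$ lowers the degree. So in the flat case the same induction gives $\deg(G-sa)\le0$.

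Two elements of $Q_{l+1}$ which agree modulo $(z)^l$ differ by a form of order $l$ in $z$, whose coefficients lie in $\cL$ and have degree at most $1$. If we add to $a$ a form $b$ of order $l$, then $u_a$ changes by $(\hat b\varphi)|_{y=0}$ modulo $(z)^{l+1}$. Bijectivity now follows from Lemma \ref{l1} by induction on $l$. This proves Lemma \ref{l2}.

\begin{lemma}\label{l3}
If $\cL$ has a WKB curve, then $\Psi$ is a WKB curve. If $\cL$ has a flat WKB curve, then $\Psi$ is flat.
\end{lemma}
\proof Apply Lemma \ref{l2} with one variable $z$. Suppose that $u\in Q_m$ satisfies $(\log u)_+=zt/\hbar$. Lift $u$ to $Q_{m+1}$. An element of $\cL$ of degree at most $1$ can have any regular part of degree at most $1$. So we can correct the coefficient of $z^m$ and keep the equality modulo $z^{m+1}$. The limit satisfies (\ref{BA}), hence equals $\Psi(z)$. Thus $\deg\log\Psi\le1$. Also $\Psi'(0)=t/\hbar+\gamma(t/\hbar)$, so $\Psi$ is a WKB curve.

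Write $\Psi=u_a$. If $\varphi$ is flat, then $\deg(\log\Psi-a)\le0$. Since $a$ is regular, the polar part of $\log\Psi$ has degree at most $0$. This proves Lemma \ref{l3}.

\begin{lemma}\label{l4}
Let $g=\sum g_my^m\in\kappa[[y]]$ and $c\in\kappa\setminus\C$. If $g(y+cz)\in\kappa\otimes_\C\C[[y,z]]$, then $g$ is a polynomial.
\end{lemma}
\proof The Taylor coefficients of $g(y+cz)$ span a finite-dimensional space over $\C$. This space contains $g_m,g_mc,\dots,g_mc^m$ for every $m$, and $c$ is transcendental over $\C$. So $g_m=0$ for large $m$. This proves Lemma \ref{l4}.

\medskip
The next lemma is used only in \S6.

\begin{lemma}\label{l5}
Let $\alpha_1,\dots,\alpha_N\in V^*$ be nonzero, and let $q_1,\dots,q_N\in S$ be homogeneous of positive degree. Suppose that for every $I\subset\{1,\dots,N\}$
\begin{equation}\label{star}
\{k: q_j(k)=0\text{ for all }j\in I\}\cap\operatorname{span}(\alpha_j:j\in I)=\{0\}.
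\end{equation}
Then the graded algebra $R=\{p\in S: q_j\mid\partial_{\alpha_j}p\text{ for all }j\}$ contains $n$ homogeneous polynomials whose only common zero is the origin.
\end{lemma}
\proof We use the following consequence of primary decomposition and the Zariski--Nagata theorem \cite[Theorem 3.14]{E}. For every ideal $\mathfrak a\subset S$ there is $m$ such that a polynomial vanishing to order $m$ at all zeros of $\mathfrak a$ belongs to $\mathfrak a$.

For a closed cone $Z\subset V^*$, let $R(Z,M)$ be the space of polynomials $p$ such that each $\partial_{\alpha_j}p$ vanishes to order at least $M$ on $Z\cap\{q_j=0\}$. We claim that for every $w\ne0$ some homogeneous $p\in R(Z,M)$ of positive degree has $p(w)\ne0$. For $Z=V^*$ and large $M$ we have $R(Z,M)\subset R$. The lemma then follows by taking powers of a common degree and $n$ general linear combinations of them.

If $w\notin Z$, take $f^{M+1}$, where $f$ is homogeneous and vanishes on $Z$ but not at $w$. For $w\in Z$ we use induction on $\dim Z$.

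Let $Y$ be a component of $Z$, with prime ideal $\fp$. Put $I_Y=\{j:q_j\in\fp\}$, and let $\beta_1,\dots,\beta_s$ be a basis of $\Pi=\operatorname{span}(\alpha_j:j\in I_Y)$ chosen among these $\alpha_j$. By (\ref{star}) the map $Y\to V^*/\Pi$ is finite, hence immersive at a general point. So there are homogeneous $g_1,\dots,g_s\in\fp$ with $\delta=\det(\partial_{\beta_a}g_b)\notin\fp$. Choose a homogeneous $h_Y\notin\fp$ of positive degree which is divisible by $\delta$, is divisible by $q_j$ for all $j\notin I_Y$, and vanishes on the other components of $Z$. The cone $Z'=\bigcup_Y(Y\cap\{h_Y=0\})$ has smaller dimension. It suffices to show that, for large $M'$, every homogeneous $p\in R(Z',M')$ agrees on $Z$ with a homogeneous element of $R(Z,M)$.

Fix $Y$. Let $\theta_1,\dots,\theta_s$ be the combinations of the $\partial_{\beta_a}$ over $S[1/\delta]$ with $\theta_ag_b=\delta_{ab}$. They commute. In multi-index notation, put
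$$
\tilde c=\sum_{1\le|\mu|\le M}\frac{(-g)^\mu}{\mu!}\,\theta^\mu p .
$$
The sum for $\theta_a(p+\tilde c)$ telescopes, and the result lies in $\fp^MS[1/h_Y]$.

Each term of $\tilde c$ is an element of $\delta^{-2M}\fp$ times a derivative of order less than $M$ of some $\partial_{\alpha_j}p$ with $j\in I_Y$. For large $M'$ all these derivatives lie in $\fp^M+(h_Y^{3M+1})$. Hence $\tilde c$ is congruent modulo $\fp^{M+1}S[1/h_Y]$ to a homogeneous $c_Y\in h_Y^{M+1}\fp$ of the same degree as $p$. For $j\in I_Y$, the polynomial $\partial_{\alpha_j}(p+c_Y)$ vanishes to order $M$ at a general point of $Y$, hence on all of $Y$.

The polynomial $\tilde p=p+\sum_Yc_Y$ agrees with $p$ on $Z$. The first derivatives of $c_Y$ vanish to order $M$ on $\{h_Y=0\}$. Consider a point of $Z\cap\{q_j=0\}$. If it lies on a component $Y$ with $j\in I_Y$, then the other corrections do not affect the condition at this point, so the condition holds. Otherwise all $h_Y$ vanish at the point. It then lies in $Z'$, where the condition holds for $p$ and for each $c_Y$. Thus $\tilde p\in R(Z,M)$. This proves Lemma \ref{l5}.

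\section{The Schur space and its localizations}

\noindent{\bf Definition.} {\em A {\rm system of type $P$} is a tuple of commuting operators $L_1,\dots,L_n\in D$ with $\sigma(L_i)(0,k)=P_i(k)$. Two systems are {\rm equivalent} if they differ by a formal change of variables tangent to the identity and by conjugation with a unit of $\cO$.

A {\rm Schur space of type $P$} is a subspace $W\subset F$ with $1\in W$, $\gr W=S$ and $P_iW\subset W$ for all $i$. We put $A(W)=\{a\in F:aW\subset W\}$. A {\rm Schur pair} is a pair $(A,W)$ with an algebra $\C[P]\subset A\subset A(W)$.}

\medskip
Call $\psi\in F[[x]]$ a {\em WKB function} if
$$
\psi(0)=1,\qquad\deg\log\psi\le1,\qquad\deg(\partial_i\psi(0)-k_i)\le0 .
$$
The component of degree $1$ of $\log\psi$ is the {\em phase} $\Phi=k\cdot x+O(x^2)$. For $L\in D$ the leading term of $L\psi/\psi$ is $\sigma(L)(x,d\Phi)$. It is nonzero if $L\neq0$, as one sees from the lowest terms in $x$. Therefore
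\begin{equation}\label{ord}
\deg(L\psi/\psi)=\operatorname{ord}L .
\end{equation}
In the same way, $l\mapsto(l(\partial)\psi)(0)$ preserves leading terms on $S$.

\begin{prop}\label{p1}
A system of type $P$ has a unique WKB function $\psi$ with $L_i\psi=P_i\psi$ for all $i$. If $Q\in D$ commutes with all $L_i$, then $Q\psi=a\psi$ for some $a\in F$. The span $W$ of the Taylor coefficients of $\psi$ is a Schur space, and equivalent systems have the same $W$.
\end{prop}
\proof By the implicit function theorem, the equations $\sigma(L_i)(x,\omega)=P_i(k)$ and $\omega(0)=k$ have a unique solution $\omega$ over $S[1/J][[x]]$. It is homogeneous of degree $1$. The symbols Poisson commute, so the graph of $\omega$ is Lagrangian, and $\omega=d\Phi$ with $\Phi(0)=0$. The Hamiltonian fields of the symbols restrict on this graph to commuting fields
$$
\xi_i=\sum_j\frac{\partial\sigma(L_i)}{\partial k_j}(x,d\Phi)\,\partial_j .
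$$
These have degrees $d_i-1$, and they form a frame, since their determinant at $x=0$ is $J$.

Let $\chi=\Phi+(\text{terms of degree}\le0)$, and write $e^{-\chi}L_ie^\chi=P_i+\varepsilon_i$, where $L_i$ is applied to $e^\chi$. For $f$ of finite degree,
\begin{equation}\label{tr}
e^{-\chi}L_i(e^\chi f)=(P_i+\varepsilon_i)f+\xi_if+(\text{terms of degree}\le\deg f+d_i-2).
\end{equation}
Suppose that $\deg\varepsilon_i\le d_i-1-m$ for all $i$, and let $e_i$ be the component of this degree. For $\chi=\Phi$ this holds with $m=0$. From $L_iL_je^\chi=L_jL_ie^\chi$ and (\ref{tr}) we get $\xi_ie_j=\xi_je_i$. So there is a unique $\chi_m$ of degree $-m$ with
\begin{equation}\label{rec}
\xi_i\chi_m=-e_i,\qquad\chi_m(0)=0 .
\end{equation}
Adding $\chi_m$ to $\chi$ replaces $m$ by $m+1$. This constructs $\psi=\exp(\Phi+\sum_{m\ge0}\chi_m)$.

Suppose that $f\psi$ is another solution, with $f$ of finite degree. By (\ref{tr}), the leading term of $f-f(0)$ is killed by all $\xi_i$. Hence $f=f(0)$. This gives uniqueness and the statement about $Q$. The remarks before the proposition give $\gr W=S$. We have $P_iW\subset W$ because $P_i\psi=L_i\psi\in W[[x]]$. An equivalence replaces $\psi$ by $g(x)\psi(\tau(x))$, where $g(0)=1$ and $\tau$ is the change of variables, and this does not change $W$. This proves Proposition \ref{p1}.

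\begin{prop}\label{p2}
Let $\gr W=S$, and let $\psi\in W[[x]]$ be a WKB function. Then
$$
D\psi=\{u\in W[[x]]:\deg(u/\psi)<\infty\}.
$$
Hence every $a\in A(W)$ defines a unique $L_a\in D$ with $L_a\psi=a\psi$. The map $a\mapsto L_a$ is an embedding of algebras, $\operatorname{ord}L_a=\deg a$, and $\sigma(L_a)(0,k)$ is the leading term of $a$.
\end{prop}
\proof Let $\deg(u/\psi)\le d$ and $u\in(x)^m$. For $|I|=m$, the coefficients of $x^I$ in $u$ and in $u/\psi$ coincide. This coefficient therefore lies in $W$ and has degree at most $d$. So it equals $(l_I(\partial)\psi)(0)$ for some $l_I\in S$ of degree at most $d$. Subtract $\sum x^Il_I(\partial)\psi$ from $u$ and repeat. In the limit $u=L\psi$, with $\operatorname{ord}L\le d$. The other statements follow from (\ref{ord}). This proves Proposition \ref{p2}.

\bigskip
We now attach a local field to each irreducible component $H$ of $\{J=0\}$. Take the graded ring of homogeneous rational functions with no pole along $H$. Complete each homogeneous part along $H$, and call the result $\hat O$.

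Since $P$ is finite, we may number the $P_i$ so that $P_1,\dots,P_{n-1}$ are algebraically independent on $H$. Every homogeneous rational function on $H$ satisfies a homogeneous minimal equation over $\C[P_1,\dots,P_{n-1}]$. By Hensel's lemma it has a unique homogeneous lift to $\hat O$ satisfying the same equation. The lifts form a graded field $\kappa[\hbar,\hbar^{-1}]$. Here $\kappa$ is the function field of the projectivization of $H$, and $\hbar$ is a chosen element of degree $-1$.

At a general point of $H$, the common kernel of $dP_1,\dots,dP_{n-1}$ is a line. Since $J$ vanishes there, this line is the kernel of $dP$. Call $v\in V$ {\em transversal} if, for every $H$, it does not annihilate all these lines. A general $v$ is transversal. Fix one, and define $t$ by
$$
k\cdot v=c+t/\hbar ,
$$
where $c\in\kappa\hbar^{-1}$ is the lift of $(k\cdot v)|_H$. Then $t$ is a uniformizer, and $\hat O=\kappa[[t]][\hbar^{\pm1}]$. We obtain an embedding which preserves degrees,
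$$
F\hookrightarrow E_H=\kappa((t))((\hbar)).
$$
Write $k=\hbar^{-1}\bar k(t)$. The covector $\alpha_H=\bar k'(0)\in V^*\otimes\kappa$ spans the kernel of $dP$ along $H$, and $\alpha_H\cdot v=1$.

A Schur space lies in at most one lattice of $E_H$. Indeed, suppose that $\gamma$ and $\gamma'$ define two of them. The lowest term in $\hbar$ of $\gamma-\gamma'$ is a $\kappa$-linear map on $\kappa[[t]]$ which kills some $t^M\kappa[[t]]$. It also kills $\hbar^{\deg l}l$ for all homogeneous $l\in S$. The $\kappa$-span of these elements contains $\kappa[t]$, so the map is zero.

\begin{prop}\label{p3}
The Schur space $W$ of a system lies in a lattice $\cL_H\subset E_H$, and $A(W)\cL_H\subset\cL_H$.
\end{prop}
\proof Write $e^{-k\cdot x}\psi=\sum c_I(k)x^I$. The logarithm of this series has degree at most $1$, and its part linear in $x$ has degree at most $0$. Hence $\deg c_I\le|I|/2$. So
$$
T=\sum_Ic_I(k)\,\partial_k^I=1+T_1+T_2+\cdots,
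$$
where $T_m$ is a differential operator in $k$ of finite order, homogeneous of degree $-m$. The inverse $T^{-1}$ has the same form, and both act on $E_H$. For $l\in S$ we have $Tl=(l(\partial)\psi)(0)$. Thus $W=T(S)$, and we put $\cL_H=T(E^+)$.

Call a series of homogeneous differential operators {\em regular} if its coefficients lie in $\hat O$. Such a series preserves $E^+$. Let $a\in A(W)$ and $L_a=\sum x^Il_I(\partial)$. Evaluating $l(\partial)L_a\psi$ at $x=0$ gives
$$
aT=T\sum_Il_I(k)\,\partial_k^I .
$$
This holds on $S$, hence as an identity of operators. So $T^{-1}aT$ is regular, and $a\cL_H\subset\cL_H$.

Next let $\lambda$ be a homogeneous element of $\kappa[\hbar^{\pm1}]$. Let $\sum a_i\lambda^i=0$ be its minimal equation, with $a_i\in\C[P]$. Write $T^{-1}\lambda T=\lambda+\Delta_1+\Delta_2+\cdots$, where $\Delta_m$ has degree $\deg\lambda-m$. Assume that $\Delta_1,\dots,\Delta_{m-1}$ are regular. Conjugate the equation by $T$ and take the component which lies $m$ degrees below the top. This shows that
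$$
\sum_ia_i\sum_{r+s=i-1}\lambda^r\Delta_m\lambda^s
$$
is regular. This operation on $\Delta_m$ preserves regular operators, and it multiplies the coefficients of top order by the unit $\sum ia_i\lambda^{i-1}$. By descending induction on the order, all coefficients of $\Delta_m$ are regular. Therefore $\cL_H$ is a $\Lambda$-subspace.

Since $T$ preserves leading terms, $\cL_H$ is the graph of a $\Lambda$-linear map $\gamma:E^+\to E^-$ which lowers the degree. We have $\gamma(1)=0$ because $1\in W$. Finally, fix $N$. The first $N$ components of $T^{-1}$ lower the order in $t$ by a bounded amount. So for large $M$ and $f\in t^M\kappa[[t]][[\hbar]]$, the element $T^{-1}f$ is regular modulo $\hbar^N$. This means that $\deg\gamma f\le-N$. This proves Proposition \ref{p3}.

\section{The Krichever correspondence}

\noindent{\bf Definition.} {\em A Schur space $W$ is {\rm admissible} if, for every component $H$ of $\{J=0\}$, it lies in a lattice $\cL_H\subset E_H$ whose Baker--Akhiezer function $\Psi_H$ satisfies
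$$
\log\Psi_H=O(\hbar^{-1}).
$$}

\begin{theorem}\label{t1}
The map $(L_1,\dots,L_n)\mapsto W$ is a bijection from the equivalence classes of systems of type $P$ onto the admissible Schur spaces of type $P$. Moreover:
\begin{enumerate}
\item The centralizer of the system in $D$ is isomorphic to $A(W)$ as a filtered algebra. So the commutative subalgebras of $D$ which contain the system correspond to the Schur pairs $(A,W)$.
\item $W=\{f\in F: f\in\cL_H\text{ for all }H\}$. So the system is determined up to equivalence by $P$ and the finitely many functions $\Psi_H$.
\item The system is equivalent to one with constant principal symbols if and only if all $\Psi_H$ are flat.
\end{enumerate}
\end{theorem}
\proof
\underline{Admissibility.} Let $\psi$ be the WKB function of a system. By Proposition \ref{p3}, $\psi\in\cL_H[[x]]$. Since $c\in\Lambda$, the series
\begin{equation}\label{line}
\varphi(y)=e^{-cy}\psi(yv)
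\end{equation}
is a WKB curve in $\cL_H$. By Lemma \ref{l3}, $W$ is admissible.

\smallskip
\underline{Injectivity.} Let two systems have the same $W$, and suppose that their WKB functions $\psi$ and $\psi'$ agree modulo $(x)^m$, where $m\ge1$. Their coefficients of order $m$ differ by elements of $W$ of degree at most $1$, and of degree at most $0$ if $m=1$. The elements of $W$ of degree at most $1$ are spanned by $1$ and the $\partial_i\psi(0)$. So we can replace $\psi$ by $(1+g_m)\psi(x+\tau_m)$ and obtain agreement modulo $(x)^{m+1}$. Here $g_m$ and $\tau_m$ are homogeneous of order $m$ in $x$, and $\tau_1=0$. These transformations converge to an equivalence which carries $\psi$ to $\psi'$. By (\ref{ord}) it carries the first system to the second.

\smallskip
\underline{Surjectivity.} Let $W$ be admissible. We construct a WKB function in $W[[x]]$. Start with $1+\sum x_iw_i$, where $w_i\in W$ has leading term $k_i$.

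Suppose that $\psi$ is a polynomial in $x$ over $W$, with terms of order less than $m$, such that $\deg\log\psi\le1$ modulo $(x)^m$. For $|I|=m$, let $r_I\in F$ be the coefficient of $x^I$ in $\log\psi$. Adding $w_Ix^I$ to $\psi$ changes $r_I$ to $r_I+w_I$. So we need $w_I\in W$ with $\deg(r_I+w_I)\le1$.

Apply Lemma \ref{l2} to $\cL_H$, with the WKB curve $\Psi_H$ and $z=x$. It gives $u_H\in\cL_H$ with $\deg(r_I+u_H)\le1$. If $\deg r_I\ge2$, then the leading term of $r_I$ is minus that of $u_H$, so it has no pole along $H$. This holds for every $H$, and the leading term lies in $S[1/J]$. It is therefore a polynomial. Subtract from $r_I$ an element of $W$ with this leading term, and add the same element to every $u_H$. After finitely many such steps we obtain $w_I$.

This yields a WKB function $\psi\in W[[x]]$. By Proposition \ref{p2}, the operators $L_{P_1},\dots,L_{P_n}$ form a system of type $P$ with WKB function $\psi$. Its Schur space lies in $W$ and has the same leading terms, so it equals $W$.

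\smallskip
\underline{Item 1.} If $Q$ lies in the centralizer, then $Q\psi=a\psi$ by Proposition \ref{p1}. Since $Q\psi\in W[[x]]$, we have $a\in A(W)$. The inverse map is given by Proposition \ref{p2}.

\smallskip
\underline{Item 2.} If a nonzero $f\in F$ lies in all $\cL_H$, then its leading term is a polynomial, as above. In particular $\deg f\ge0$. Subtracting elements of $W$, we reach zero in finitely many steps.

\smallskip
\underline{Item 3.} If the symbols are constant, then $\Phi=k\cdot x$, and the curve (\ref{line}) is flat. By Lemma \ref{l3}, $\Psi_H$ is flat. Conversely, let all $\Psi_H$ be flat. By Lemma \ref{l2}, for each $H$ we have $\psi=u_a$ with $a$ regular and $\deg(\log\psi-a)\le0$. So the Taylor coefficients of $\Phi$ have no poles, and they are linear forms in $k$. Thus $\Phi=k\cdot\tau(x)$. In the coordinates $\tau$ we get $\sigma(L_i)(x,k)=P_i(k)$. This proves Theorem \ref{t1}.

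\begin{nt}{\em
The theorem shows that admissibility does not depend on the choices made in \S3. The geometric data of \cite{KOZ} are recovered from $(A,W)$ as the Proj of the Rees algebra of $A$, its divisor at infinity, and the sheaf of the Rees module of $W$. The embedding in $F$ plays the role of the formal trivializations. A flag in $\mathbb P(V^*)$ with local parameters embeds $F$ in an $n$-dimensional local field, as in \cite{O}.}
\end{nt}

\begin{nt}{\em
The test is explicit. Let $a_m(t)$ be the coefficient of $\hbar$ in $\gamma(t^m)$. The terms $y$ and $y^2$ of $\log\Psi$ give no condition. The term $y^3$ gives
$$
(a_3-3ta_2+3t^2a_1)_-=0 .
$$
For example, let $P=(k_1^2,k_2)$, and let $W$ be generated over $\C[P]$ by $1$ and $k_1+k_2^3/k_1^3$. With $\hbar=1/k_2$ and $t=k_1/k_2$ we find $a_1=t^{-3}$, $a_2=0$ and $a_3=t^{-1}$. So this Schur space does not come from differential operators.}
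\end{nt}

The {\em rank} of an elliptic ring $B\cong A$ is the degree of $\C(k)$ over the field of fractions of $\gr A$. In rank one, the points of the Sato Grassmannian in Theorem \ref{t1} come from curves.

\begin{prop}\label{p4}
If $B$ has rank one, then the stabilizer in $\Lambda((t^{-1}))$ of the point $U_H$ attached to $\cL_H$ contains elements of all sufficiently large orders in $t$.
\end{prop}
\proof Let $\mathcal A=\{a\in E_H:a\cL_H\subset\cL_H\}$. This algebra contains $\Lambda$ and $A$, and it is closed under limits. The conductor of $S$ into $\gr A$ is a nonzero homogeneous ideal. So there is $m_0\ge1$ such that, for each $m\ge m_0$, some $a_m\in\mathcal A$ of degree $0$ has a leading term of order $m$ in $t$. We may take $a_{m+m_0}=a_{m_0}a_m$, and then $a_m\to0$. Hence every nonzero element of $t^{m_0}\kappa[[t]]$ is a leading term of $\mathcal A$.

By successive approximation in $\hbar$, for each $m\ge m_0$ we find $a\in\mathcal A$ such that $a_+-t^m$ is a polynomial in $t$ of degree less than $m_0$. This element lies in $\Lambda((t^{-1}))$ and stabilizes $U_H$. This proves Proposition \ref{p4}.

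\medskip
By the Krichever correspondence for curves \cite{M}, $U_H$ is then the image of a projective curve over $\Lambda$ with a torsion free sheaf of rank one.

\section{Coefficients of the operators}

From now on the principal symbols are constant, that is, $\sigma(L_i)=P_i(k)$.

\medskip
\noindent{\bf Definition.} {\em A nonzero $\alpha\in V^*$ is an {\rm axis} if $\partial_\alpha P_1,\dots,\partial_\alpha P_n$ have a nonconstant common factor.}

\medskip
We scale the axes by $\alpha\cdot v=1$. They are then exactly those $\alpha_H$ which lie in $V^*$. So there are at most $\deg J=\sum(d_i-1)$ of them.

Fix $k_0$ with $J(k_0)\ne0$. Let $L_i^{(1)}(x,k)$ be the part of $L_i$ of order $d_i-1$. Call the system {\em normalized} if $L_i^{(1)}(x,k_0)=0$ for all $i$. For $m=0$, equation (\ref{rec}) reads $\xi_i\chi_0=-L_i^{(1)}$. So the system is normalized exactly when $\chi_0(x,k_0)=0$. Every system becomes normalized after conjugation by $\exp\chi_0(x,k_0)$. This conjugation is the substitution $\partial\mapsto\partial+\theta$, where the components of $\theta$ are fixed linear combinations of the coefficients of the $L_i^{(1)}$. Gauge equivalent systems have the same normalization.

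\begin{theorem}\label{t2}
Let $L_1,\dots,L_n$ be a normalized system with constant principal symbols. Then all coefficients of all operators in its centralizer belong to the algebra
$$
\cR=\C[x]\bigl[\,f(\alpha\cdot x):\ \alpha\text{ an axis},\ f\in\cG\,\bigr],\qquad\cG=\C[[y]].
$$
Finitely many functions $f$ and their derivatives suffice. If the $L_i$ are holomorphic near a disc $\{yv:|y|<r\}$ with $v$ transversal, then $\cG$ can be replaced by the ring of holomorphic functions on $|y|<r$.
\end{theorem}
\proof We treat both rings $\cG$ together. The algebra $\cR$ is closed under differentiation, and its restriction to the line $x=yv$ lies in $\cG$.

Write $\psi=\exp(k\cdot x+\chi)$ with $\chi=\sum_{j\ge0}\chi_j$. The fields $\xi_i$ now have coefficients independent of $x$. So (\ref{rec}) shows by induction that
\begin{equation}\label{fin}
\chi_j\in S[1/J]\otimes_\C\cO,\qquad\chi_j(yv)\in S[1/J]\otimes_\C\cG .
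\end{equation}
The tensor products here are algebraic, that is, they consist of finite sums.

\smallskip
\underline{Step 1. A local formula.} Fix $H$. By Theorem \ref{t1}, $\Psi_H$ is flat. Thus
$$
\Psi_H=e^{yt/\hbar}e^\eta,\qquad\eta=\sum_{j\ge0}\hbar^j\eta_j(y,t),\qquad\eta_j\in t^{-1}\kappa[t^{-1}][[y]].
$$
By Lemma \ref{l2}, $\psi=(\exp(\hat a)\Psi_H)|_{y=0}$, where
$$
a=k\cdot x+\beta,\qquad\beta=\sum_{j\ge0}\hbar^j\beta_j(x,t),\qquad\beta_j\in\kappa[[t]][[x]].
$$
On $e^{yt/\hbar}f$ with $f\in\cN$, the operator $\hat a$ acts on $f$ as $\sum_i\partial_t^ia\cdot(\hbar\partial_y)^i/i!$. This is clear for polynomials in $t$, and it follows in general by passing to the limit. Put $\zeta=\bar k'(t)\cdot x$. We obtain
$$
e^\chi=\bigl(\exp(\beta+\zeta\partial_y+\hbar\Gamma)\,e^\eta\bigr)\big|_{y=0}=e^\beta\,\bigl(\exp(\hbar\Gamma)\,e^\eta\bigr)\big|_{y=\zeta},
$$
where
$$
\Gamma=\sum_{i\ge2}\frac{\hbar^{i-2}}{i!}\,(\bar k^{(i)}(t)\cdot x)\,\partial_y^i+\sum_{i\ge1}\frac{\hbar^{i-1}}{i!}\,(\partial_t^i\beta)\,\partial_y^i .
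$$
Take logarithms and compare powers of $\hbar$. This gives
\begin{equation}\label{key}
\hbar^{-j}\chi_j=\beta_j(x,t)+\eta_j(\zeta,t)+\nu_j .
\end{equation}
Here $\nu_0=0$, and $\nu_j$ is a polynomial over $\mathbb Q$ in finitely many of the quantities
$$
\bar k^{(i)}(t)\cdot x,\qquad\partial_t^i\beta_l,\qquad(\partial_y^i\eta_l)(\zeta,t)\qquad(l<j).
$$

\underline{Step 2. Induction.} Put $\cG_H=\cG$ if $\alpha_H\in V^*$, and $\cG_H=\C[y]$ otherwise. We have $\zeta=\alpha_H\cdot x+O(t)$. So Taylor's formula gives
\begin{equation}\label{tay}
g(\zeta)\in(\kappa\otimes\cR)[[t]]\qquad\text{for }g\in\kappa\otimes\cG_H .
\end{equation}
We prove the following by induction on $j$, for all $H$ at once:
$$
\eta_j\in(\kappa\otimes\cG_H)[t^{-1}],\qquad\chi_j\in S[1/J]\otimes\cR,\qquad\beta_j\in(\kappa\otimes\cR)[[t]].
$$
The induction hypothesis and (\ref{tay}) give $\nu_j\in(\kappa\otimes\cR)((t))$.

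Restrict (\ref{key}) to the line $x=yv$, on which $\zeta=y$. Then $\eta_j$ is the polar part of $\hbar^{-j}\chi_j-\nu_j$. By (\ref{fin}) it is a finite sum
$$
\eta_j=\sum_sg_s(y)\,t^{-s},\qquad g_s\in\kappa\otimes\cG .
$$

Suppose that $\alpha_H\notin V^*$. We show that the $g_s$ are polynomials, by descending induction on $s$. The coefficient of $t^{-s}$ in $\eta_j(\zeta,t)$ is $g_s(\alpha_H\cdot x)$ plus a polynomial in $x$ which comes from the $g_{s'}$ with $s'>s$. By (\ref{key}) and (\ref{fin}) this coefficient lies in $\kappa\otimes\cO$. Choose $v'\in V$ with $\alpha_H\cdot v'\notin\C$, and put $x=yv+zv'$. Lemma \ref{l4} shows that $g_s$ is a polynomial. The first assertion now holds for every $H$.

By (\ref{key}) and (\ref{tay}), the polar part of $\hbar^{-j}\chi_j$ along every $H$ has coefficients in $\kappa\otimes\cR$. Write $\chi_j\equiv\sum r_s(k)f_s(x)$ modulo $S[1/J]\otimes\cR$, where the $f_s$ are linearly independent in $\cO/\cR$. Each $r_s$ is homogeneous of degree $-j$ and has no poles. For $j>0$ it is therefore zero. For $j=0$ it is constant, and then it is zero because $\chi_0(x,k_0)=0$. This is the second assertion. The third follows from (\ref{key}).

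\smallskip
\underline{Step 3. The operators.} Let $Q\psi=a\psi$ with $a\in F$. This equation reads $Q(x,k+\partial+d\chi)1=a$. It expresses each homogeneous part of $Q(x,k)$ polynomially through $a$, the $k$-derivatives of the higher parts, and the $x$-derivatives of the $\chi_j$. By descending induction, all parts lie in $S[1/J]\otimes\cR$. So the coefficients of $Q$ lie in $\cR$.

Finally, $\gr A(W)$ is a $\C[P]$-submodule of $S$. Hence the centralizer is finitely generated, and finitely many functions $f$ suffice. This proves Theorem \ref{t2}.

\begin{nt}{\em
If $P$ has no axis, then a normalized system and its centralizer lie in the Weyl algebra. On the other hand, the operators $\partial_i^2+u_i(x_i)$ show that the functions $f$ can be arbitrary. Theorem \ref{t3} below shows that any finite set of directions can occur.}
\end{nt}

\section{Singularities and hyperplane arrangements}

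The normalization of \S5 also applies to operators with meromorphic coefficients. It creates no new poles, and it removes every pole which a gauge transformation can remove.

\begin{theorem}\label{t3}
\begin{enumerate}
\item Let $L_1,\dots,L_n$ be normalized commuting operators with meromorphic coefficients on a domain in $V$ and with constant principal symbols $P_i$. Then each component of their polar set lies in a hyperplane $\alpha\cdot x={\rm const}$, where $\alpha$ is an axis.
\item Let $f_j=\alpha_j\cdot x+c_j$, $1\le j\le N$, define any distinct hyperplanes in $V$. Then there is an elliptic commutative ring of rank one, with rational coefficients and constant principal symbols, whose polar set is exactly $\{f_1\cdots f_N=0\}$. None of these poles can be removed by a gauge transformation.
\end{enumerate}
\end{theorem}
\proof
1. Let $p$ be a smooth point of the polar set $\Sigma$, and suppose that the conormal at $p$ is not an axis. Then a general $v\in T_p\Sigma$ is transversal. Choose $w\notin T_p\Sigma$ and put $x_0=p+\varepsilon w$ with small $\varepsilon>0$. Since $v$ is tangent to $\Sigma$, the disc $\{x_0+yv:|y|<b\sqrt\varepsilon\}$ misses $\Sigma$, for some $b>0$ independent of $\varepsilon$.

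Apply Theorem \ref{t2} with origin $x_0$. The coefficients extend holomorphically to the convex set
$$
\{x:|\alpha\cdot(x-x_0)|<b\sqrt\varepsilon\text{ for all axes }\alpha\}.
$$
For small $\varepsilon$ this set contains $p$, which is a contradiction. So all conormals of $\Sigma$ are axes. There are finitely many axes up to scale, and item 1 follows.

\smallskip
2. \underline{Choice of polynomials.} We construct homogeneous $q_1,\dots,q_N\in S$ of positive degree with the following properties:
\begin{itemize}
\item[a)] $q_j':=\partial_{\alpha_j}q_j=\prod_{i<j}q_i^2$;
\item[b)] $q_j(\alpha_l)\ne0$ for all $j$ and $l$;
\item[c)] the $q_j$ are pairwise coprime;
\item[d)] condition (\ref{star}) holds.
\end{itemize}
Suppose that $q_1,\dots,q_{j-1}$ are chosen. Condition a) determines $q_j$ up to a homogeneous polynomial $r$ with $\partial_{\alpha_j}r=0$. By Euler's identity, a) and b), we have $q_j(\alpha_j)\ne0$. At any point outside $\C\alpha_j$, a general $r$ makes $q_j$ nonzero. So we can make $q_j$ nonzero at any given finite set of nonzero points. This gives b) and c).

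For d), let $j$ be the largest element of $I$. The common zeros in $\operatorname{span}(\alpha_i:i\in I)$ of the $q_i$ with $i\in I\setminus\{j\}$ form a cone. By induction, this cone meets a subspace of codimension at most one only at the origin. It is therefore a finite union of lines, and we make $q_j$ nonzero on them.

\smallskip
\underline{The operators.} Let $R$ be the algebra of Lemma \ref{l5}. We identify $p\in S$ with $p(\partial)$, and put
$$
K_j=q_j-f_j^{-1}q_j',\qquad K=K_1K_2\cdots K_N .
$$
Let $\cE$ be the ring of formal pseudo-differential operators $\sum_{j\le m}a_j(x,k)$, where $a_j$ is a finite sum of products of elements of $\C[x][1/f_1\cdots f_N]$ and homogeneous rational functions of $k$ of degree $j$. For an irreducible homogeneous $h\in S$, let $\cE_h$ be the subring in which $h$ does not occur in the denominators. An element of $\cE_h$ is invertible in $\cE_h$ if its leading term is independent of $x$ and prime to $h$. The intersection of all $\cE_h$ is the ring of differential operators. We claim that $KpK^{-1}$ is a differential operator for every $p\in R$.

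First consider one factor, and omit its index. From $[q,f]=q'$ we get $K=f^{-1}q^{-1}fq^2$. Also $fpf^{-1}=p-(\partial_\alpha p)f^{-1}$. Hence
\begin{equation}\label{dar}
q^2=(f^{-1}qf)\,K,\qquad KpK^{-1}=f^{-1}\Bigl(p-\frac{\partial_\alpha p}{q}\,f^{-1}q\Bigr)f .
\end{equation}
The last operator is differential, since $q$ divides $\partial_\alpha p$.

Now return to the product, and fix $h$. If $h$ divides no $q_i$, then $K$ is invertible in $\cE_h$, and $KpK^{-1}\in\cE_h$. Otherwise $h$ divides exactly one $q_i$, and $K_1,\dots,K_{i-1}$ are invertible in $\cE_h$. By a), for $j>i$ we have $K_j\equiv q_j$ modulo the left ideal $\cE_hq_i^2$. This ideal is stable under right multiplication by operators in $\cE_h$ with constant coefficients. Therefore
$$
K_{i+1}\cdots K_N=(1+Zq_i^2)\,g,\qquad g=\prod_{j>i}q_j,
$$
where $Z\in\cE_h$ and $Zq_i^2$ has negative order. By (\ref{dar}),
$$
K_i(1+Zq_i^2)=(1+K_iZf_i^{-1}q_if_i)\,K_i ,
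$$
and the first factor on the right is invertible in $\cE_h$. Thus $K=uK_ig$ with $u$ invertible in $\cE_h$. It follows that
$$
KpK^{-1}=u\,(K_ipK_i^{-1})\,u^{-1}\in\cE_h .
$$
This holds for all $h$, and the claim is proved.

\smallskip
\underline{Properties of the ring.} The ring $B=KRK^{-1}$ is commutative. It has constant principal symbols, and $\gr B=R$. By Lemma \ref{l5} it is elliptic. It has rank one, because $R$ contains the ideal of $S$ generated by $\prod q_j^2$. Its coefficients are regular outside the arrangement.

We have $K=\bigl(1-\sum_jf_j^{-1}q_j'/q_j+\cdots\bigr)\prod_jq_j$, where the dots have order at most $-2$. So for homogeneous $p\in R$ of degree $d$,
$$
KpK^{-1}=p-\sum_{j=1}^N\frac1{f_j^2}\,\frac{q_j'\,\partial_{\alpha_j}p}{q_j}+(\text{terms of order}\le d-3).
$$
Take for $p$ the $n$ polynomials given by Lemma \ref{l5}. The resulting system has no terms of order $d-1$, so it is normalized. The polynomials are algebraically independent, so for each $j$ one of them has $\partial_{\alpha_j}p\ne0$. Hence the system has a pole along every hyperplane $f_j=0$, and no gauge transformation removes it. This proves Theorem \ref{t3}.

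\end{document}
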